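\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ep}{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Association schemes with prescribed Schur indices and blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
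\maketitle

\begin{abstract}
The rational adjacency algebra of an association scheme is a product of matrix algebras over division algebras. When the scheme comes from a permutation group, classical theorems on Schur indices severely restrict these division algebras, but little is known for other schemes. The purpose of this paper is to determine exactly which division algebras occur: they are those that admit a positive involution. In particular, every positive integer is a Schur index over every CM field, so the Benard--Schacher theorem does not extend to association schemes. More generally, let $R$ be $\Q$ or the localization of $\Z$ at an odd prime. We prove that every $R$-order with a positive involution is, up to direct factors equal to $R$, a Schur ring over an extraspecial $2$-group. This also characterizes the blocks of adjacency algebras in odd characteristic. The Schur rings are obtained by twisting an abelian Schur ring built from partial difference sets of Latin square type. We end with some open questions.
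\end{abstract}

\section{Introduction}

This paper is about the adjacency algebras of association schemes. Over $\Q$, such an algebra is a product of simple components $M_r(D)$, where $D$ is a division algebra. The center $K$ of $D$ is the field of values of an irreducible character of the scheme, and $\sqrt{\dim_K D}$ is the \emph{Schur index} of that character. We consider the problem of deciding which $D$ can occur.

For group algebras this is the problem of the Schur subgroup of the Brauer group (see \cite{Yamada}). There, $K$ lies in a cyclotomic field, and Benard and Schacher \cite{BenardSchacher} proved that if the Schur index is $m$, then $K$ contains a primitive $m$-th root of unity. The scheme of a transitive permutation group $H$ has an adjacency algebra of the form $e\Q[H]e$, with $e$ an idempotent, so it obeys the same restrictions.

Much less is known for arbitrary schemes. Their Schur indices were studied by Herman and Rahnamai Barghi \cite{HermanBarghi}; see also \cite{Herman}. Hanaki and Yoshikawa \cite{HanakiYoshikawa} constructed schemes of rank $8$ having a quaternion division algebra over $\Q$ as a component, but every such algebra also comes from a group \cite{Yamada}. As for the center, Herman asked whether it always lies in a cyclotomic field; see \cite{HermanMalekiFusion}, where the question is examined for schemes with a transitive automorphism group. The commutative case is a question of Norton \cite{BannaiIto}. It has a positive answer when the Krein parameters are rational \cite{Munemasa} and when the rank is at most $4$ \cite{HermanMaleki}.

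The last step of our construction is related to the work of Davis, Polhill, Smith, and Swartz \cite{DPSS}, who carried constructions of partial difference sets (PDSs) from abelian groups to nonabelian groups. They twist a group of translations by linear maps, and they use the fact that the group ring relations in a partition into Latin square type PDSs depend only on the parameters. We use the same fact for a different purpose, and our groups can be described by a similar twist. Since only the parameters matter, we may sort the lines of a plane into PDSs in whatever way a given set of matrices dictates. After the twist, those matrices appear in the faithful representation of the new group, while the rest of the calculation remains abelian. Most of our work goes into finding suitable matrices.

Our results are the following. Throughout, $R$ is either $\Q$ or the ring $\Z_{(p)}$ of rational numbers with denominator prime to $p$, where $p$ is an odd prime.
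\begin{itemize}
\item[(1)] Let $\Lambda$ be an $R$-order of rank $d$ with a positive involution. There is a Schur ring $\calS$ over an extraspecial $2$-group with $R\calS \cong R^{4d+10} \times \Lambda$ (Theorem \ref{thm:main}). Every adjacency algebra is such an order, so this classifies adjacency algebras up to direct factors equal to $R$.
\item[(2)] The algebra $M_r(D)$ is a component of the rational adjacency algebra of some scheme if and only if $D$ has a positive involution, that is, if and only if $D$ is on Albert's list (Corollary \ref{cor:components}).
\item[(3)] For every CM field $K$ and every $m \ge 1$, some scheme has an irreducible character with field of values $K$ and Schur index $m$ (Corollary \ref{cor:index}). Fields of values need not lie in cyclotomic fields, even when the scheme has a regular automorphism group (Example \ref{ex:cubic}).
\item[(4)] For odd $p$, the blocks of adjacency algebras over $\F_p$ are exactly the blocks of the algebras $\Lambda/p\Lambda$, with $\Lambda$ as in (1) (Corollary \ref{cor:blocks}).
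\item[(5)] The analogue of (1) over $\Q$ holds for Jordan schemes (Corollary \ref{cor:jordan}).
\end{itemize}

To our knowledge, these are the first association schemes whose Schur indices violate the conclusion of the Benard--Schacher theorem. The division algebras are not inherited from the group, since the rational group algebras that we use are products of matrix algebras over $\Q$. We note that our schemes are imprimitive and very large.

Section \ref{sect:prelim} reviews schemes, PDSs, and involutions. In Section \ref{sect:signed}, we represent orders by $\{0,\pm1\}$-matrices with disjoint supports. Section \ref{sect:twist} turns such matrices into Schur rings, and Section \ref{sect:conseq} derives the consequences. Some open questions are collected in Section \ref{sect:next}.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Association schemes and Schur rings}

An \emph{association scheme} on a finite set $\calX$ is a partition of $\calX \times \calX$ into relations whose adjacency matrices satisfy the following:
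\begin{enumerate}
\item one of them is the identity matrix;
\item they are permuted by transposition;
\item their linear span is closed under multiplication.
\end{enumerate}
The number of relations is the \emph{rank}. The span of the matrices over a commutative ring is the \emph{adjacency algebra} over that ring.

We identify a subset of a finite group $G$ with the sum of its elements in $\Z[G]$. A \emph{Schur ring} $\calS$ over $G$ is given by a partition of $G$ such that $\{1\}$ is a part, inversion permutes the parts, and the parts span a subring of $\Z[G]$. We write $R\calS$ for their span over $R$. The relations $\{(g,h) : gh^{-1} \in S\}$, where $S$ runs over the parts, form a scheme on which $G$ acts regularly. Its adjacency algebra is $R\calS$, and transposition corresponds to inversion.

\subsection{Partial difference sets of Latin square type}
\label{sub:pds}

Let $q$ be a power of $2$, let $T = \F_q^2$, and define
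\[ t \cdot u = \Tr_{\F_q/\F_2}(t_1u_2 + t_2u_1). \]
This is a nondegenerate symmetric $\F_2$-bilinear form. Each of the $q+1$ \emph{lines} (one-dimensional $\F_q$-subspaces) of $T$ is its own orthogonal complement.

Sort the lines into nonempty classes of sizes $r_0, \dots, r_n$, and let $P_k$ be the set of nonzero vectors on the lines of class $k$. The sets $P_k$ are PDSs of Latin square type, and they form an amorphic association scheme; see \cite{vanDam} and \cite[Section 2]{DPSS}. Summing over one line at a time gives
\begin{equation}
\label{eq:theta}
\theta_k(a) := \sum_{u \in P_k} (-1)^{a \cdot u} =
\begin{cases}
r_k(q-1) & \text{if } a = 0,\\
q - r_k & \text{if } a \in P_k,\\
-r_k & \text{otherwise.}
\end{cases}
\end{equation}
Thus each $\theta_k$ is constant on each of $\{0\}, P_0, \dots, P_n$, no matter how the lines were sorted.

\subsection{Positive involutions}

An \emph{involution} of a finite-dimensional $\Q$-algebra $A$ is a linear map $\alpha \mapsto \alpha^*$ with $\alpha^{**} = \alpha$ and $(\alpha\beta)^* = \beta^*\alpha^*$. It is \emph{positive} if $\Tr_A(\alpha\alpha^*) > 0$ for all $\alpha \ne 0$, where $\Tr_A$ is the trace of left multiplication on $A$. An \emph{$R$-order with a positive involution} is a nonzero $R$-algebra $\Lambda$, free of finite rank, with an involution whose extension to $\Q\Lambda$ is positive.

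If an algebra of rational matrices is closed under transposition, then transposition is a positive involution on it. Indeed, left multiplication by $\alpha^\top$ is adjoint to left multiplication by $\alpha$ for the positive definite form $\tr(xy^\top)$. This applies to every adjacency algebra.

Recall that a \emph{CM field} is a totally imaginary quadratic extension of a totally real number field. The following classification is due to Albert.

\begin{thm}[{\cite[Section 21, Theorem 2]{Mumford}}]
\label{thm:albert}
A finite-dimensional division algebra $D$ over $\Q$, with center $K$, has a positive involution if and only if one of the following holds:
\begin{itemize}
\item[(i)] $K$ is totally real, and either $D = K$ or $D$ is a quaternion algebra that splits at all real places of $K$ or at none;
\item[(ii)] $K$ is a CM field, and for each finite place $v$, with complex conjugate $\bar v$, we have $\inv_v D + \inv_{\bar v} D = 0$, and also $\inv_v D = 0$ if $v = \bar v$.
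\end{itemize}
\end{thm}

\subsection{Hadamard matrices}

A \emph{Hadamard matrix} is a square $\{\pm1\}$-matrix with pairwise orthogonal rows. We need a theorem of Seberry.

\begin{thm}[{\cite{Seberry}}]
\label{thm:seberry}
For every positive integer $m$, there is a Hadamard matrix of order $2^km$ for all sufficiently large $k$.
\end{thm}

\section{Orders spanned by signed matrices}
\label{sect:signed}

We call nonzero $s \times s$ matrices $Y_0 = I, Y_1, \dots, Y_{n-1}$ a \emph{signed basis} if their entries lie in $\{0, \pm1\}$, their supports are pairwise disjoint, each is symmetric or skew-symmetric, and their span is closed under multiplication.

Fix an $R$-order $\Lambda$ with a positive involution. Let $\Delta = \Lambda \times R$, with the trivial involution on the second factor, and let $n$ be the rank of $\Delta$.

\begin{thm}
\label{thm:signed}
There is an isomorphism from $\Delta$ to the $R$-span of a signed basis that carries the involution to transposition. If $R = \Q$, we may also require that a given $*$-invariant subspace of $\Delta$ containing $1$ is spanned by some of the basis matrices.
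\end{thm}

The plan is to start with an arbitrary matrix representation and improve its entries. We show that entries can be rescaled individually, and that two entries can be traded for their sum and their difference. We then show that these operations are enough.

\subsection{Gluing representations}

A \emph{model} is a unital $R$-algebra homomorphism $\rho : \Delta \to M_\Omega(R)$ such that $\rho(\alpha^*) = \rho(\alpha)^\top$, where $\Omega$ is a finite set and $|\Omega|$ is a unit of $R$. Its \emph{entries} are the linear functionals $\rho_{uv} : \alpha \mapsto \rho(\alpha)_{uv}$. They lie in $\Delta^\vee = \operatorname{Hom}_R(\Delta, R)$.

The next construction uses the rank one matrices attached to the rows of a Hadamard matrix, as in \cite{Kharaghani}. It is similar in spirit to the constructions of strongly regular graphs in \cite{FonDerFlaass, Wallis}.

\begin{lem}
\label{lem:glue}
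Let $H$ be a Hadamard matrix with rows and columns indexed by $\Phi$, and let $N$ be a finite abelian group, where $|\Phi|$ and $|N|$ are units. For each $a \in \Phi$, let $\rho^a$ be a model on $\Omega$ and let $c_a : \Omega \to N$ be any function. Then
\begin{equation}
\label{eq:glue}
\tilde\rho_{(u,g,x),(v,h,y)} = \frac{1}{|\Phi|} \sum_{\substack{a \in \Phi \\ c_a(u) - c_a(v) = g - h}} H_{ax}H_{ay}\, \rho^a_{uv}
\end{equation}
defines a model on $\tilde\Omega = \Omega \times N \times \Phi$.
\end{lem}

\begin{proof}
The matrices $\Pi_a = |\Phi|^{-1}(H_{ax}H_{ay})_{x,y}$ are symmetric, pairwise orthogonal idempotents with sum $I$. Let $\sigma^a$ be the conjugate of $\rho^a \otimes I_N$ by the permutation $(u,g) \mapsto (u, g + c_a(u))$. Each $\sigma^a$ is a model, and $\tilde\rho = \sum_a \sigma^a \otimes \Pi_a$.
\end{proof}

We say that the entries \eqref{eq:glue} lie \emph{over} $(u,v)$. The nonempty fibers of the map $a \mapsto c_a(u) - c_a(v)$ are the \emph{cells} of $\Phi$ at $\{u,v\}$. Each nonzero entry over $(u,v)$ is a sum over one cell.

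We now find a model to start from. The use of sums of squares to obtain symmetric rational matrices is classical; compare \cite{Krakowski}.

\begin{lem}
\label{lem:start}
There is a model $\rho$ whose diagonal entries are all equal, whose entries generate $\Delta^\vee$, and for which $|\Omega|$ is a power of $2$ and $|\Omega| - 1$ is a unit.
\end{lem}

\begin{proof}
Call a symmetric bilinear form $b$ on a $\Lambda$-module \emph{invariant} if $b(\alpha x, y) = b(x, \alpha^* y)$. On $A = \Q\Lambda$, the form $\Tr_A(x^*y + y^*x)$ is invariant and positive definite. Let $M = \Lambda \oplus \Lambda^\vee$, where $(\alpha\varphi)(x) = \varphi(\alpha^* x)$ for $\varphi \in \Lambda^\vee$. The form just given identifies $\Q M$ with $A \oplus A$, so $M$ has a positive definite invariant form $b$ with values in $R$.

We may take $b$ to be unimodular. This is automatic if $R = \Q$. Otherwise, the form
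\[ b_0\big((x,\varphi),(y,\psi)\big) = \varphi(y) + \psi(x) \]
is invariant and unimodular, and we replace $b$ by $b_0 + p^jb$ for a large $j$.

Every symmetric bilinear form on a free $R$-module of finite rank has an orthogonal basis, since $R$ is a field or a discrete valuation ring in which $2$ is a unit. After rescaling, the norms of such a basis of $M$ are positive integers that are units. Each such integer $m$ is the norm of an integral quaternion $\xi$, by the four square theorem. The quaternions $\xi/m$, $\xi i/m$, $\xi j/m$, $\xi k/m$ are then an orthonormal $R$-basis for the form $m(x_1^2 + \cdots + x_4^2)$. Hence $M^4$ has an orthonormal basis, and in this basis $\alpha^*$ acts as the transpose of $\alpha$.

Let the factor $R$ of $\Delta$ act by scalars on one or more extra coordinates, chosen so that the degree becomes a power of $2$. This gives a model $\sigma$ on a set $\Omega'$, which we regard as an elementary abelian $2$-group. Since $\Lambda$ is a direct summand of $M$, the reduction of $\sigma$ modulo the maximal ideal of $R$ is injective.

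Apply Lemma \ref{lem:glue}, with $N$ trivial, to the translates $(\sigma_{u+a,v+a})_{u,v}$ for $a \in \Omega'$, either all taken once or all taken twice. The new degree is $|\Omega'|^2$ or $2|\Omega'|^2$, and we make the choice so that the degree minus $1$ is a unit. Every diagonal entry of the new model $\rho$ is the average of the diagonal entries of $\sigma$. The reduction of $\rho$ is still injective, because the $\Pi_a$ reduce to nonzero orthogonal idempotents. By Nakayama's lemma, the entries of $\rho$ generate $\Delta^\vee$.
\end{proof}

For the rest of this section, $\tau$ denotes the common diagonal entry in Lemma \ref{lem:start}, and
\[ L = \{\gamma \in \Delta^\vee : \gamma(1) = 0\}. \]
The off-diagonal entries of any model lie in $L$. Since $\Delta^\vee = R\tau \oplus L$, those of the model in Lemma \ref{lem:start} generate $L$.

\subsection{Profiles and moves}

Two elements of $L$ are \emph{associates} if one is a unit multiple of the other. Let $W$ be the $R$-module generated by symbols $[\gamma]$, $\gamma \in L$, subject to $[0] = 0$ and $[c\gamma] = c^2[\gamma]$ for all units $c$. It is free, with one basis element for each class of nonzero associates.

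A \emph{profile} is an element $\mu = \sum_i w_i[\gamma_i]$ of $W$ with all $w_i \ge 0$. Its \emph{support} consists of the associates of those nonzero $\gamma_i$ for which $w_i > 0$, and its \emph{moment} is
\[ m(\mu) = \sum_i w_i\, \gamma_i \otimes \gamma_i \in L \otimes_R L. \]
A \emph{move} is a replacement
\begin{equation}
\label{eq:move}
\mu' + w\big([\gamma] + [\delta]\big) \quad \longrightarrow \quad \mu' + \frac{w}{2}\big([\gamma + \delta] + [\gamma - \delta]\big),
\end{equation}
where $\mu'$ is a profile, $\gamma, \delta \in L$, and $w \in R$ is positive. It is undone by the move with data $(\gamma+\delta)/2$, $(\gamma-\delta)/2$, and $2w$. Write $\mu \sim \nu$ if finitely many moves lead from $\mu$ to $\nu$. This is an equivalence relation, and it is compatible with addition of profiles and with multiplication by nonnegative elements of $R$.

The next proof combines the argument of Jordan and von Neumann \cite{JordanVonNeumann} on the parallelogram law with the reuse of a catalyst, a device familiar from ordered monoids \cite{Fritz}.

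\begin{lem}
\label{lem:moves}
Let $\mu$ and $\nu$ be profiles, each with support generating $L$. If $m(\mu) = m(\nu)$, then $\mu \sim \nu$.
\end{lem}

\begin{proof}
First, we find a profile $\kappa$ with $\mu + \kappa \sim \nu + \kappa$. Let $W_0$ be the submodule spanned by the elements $2[\gamma] + 2[\delta] - [\gamma+\delta] - [\gamma-\delta]$, and let $f(\gamma)$ be the image of $[\gamma]$ in $W/W_0$. The map
\[ b(\gamma,\delta) = \tfrac14\big(f(\gamma+\delta) - f(\gamma-\delta)\big) \]
is symmetric and satisfies $b(\gamma,\gamma) = f(\gamma)$ and $b(0,\delta) = 0$. Subtracting the defining relations for the pairs $(\gamma + \delta, \gamma')$ and $(\gamma - \delta, \gamma')$ gives
\[ b(\gamma + \gamma', \delta) + b(\gamma - \gamma', \delta) = 2b(\gamma,\delta). \]
The case $\gamma' = \gamma$ shows that the right side equals $b(2\gamma,\delta)$. As $2$ is a unit, $b$ is biadditive. It is therefore $R$-bilinear, since $R$ is a localization of $\Z$.

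The induced map $L \otimes_R L \to W/W_0$ sends the moment of a profile to the class of that profile, so $\mu - \nu \in W_0$. Separating positive and negative terms, we obtain $\mu - \nu = \kappa' - \kappa$ for profiles $\kappa' \sim \kappa$. Thus $\mu + \kappa = \nu + \kappa' \sim \nu + \kappa$.

Next, call $\gamma \in L$ \emph{available} if $\mu \sim \mu' + \ep[\gamma]$ for some profile $\mu'$ and some positive $\ep \in R$. By splitting $\mu$ into $2^j$ equal parts, we can make any finite number of available elements appear at once. One more move then shows that a sum of two available elements is available. Associates of available elements are available, and $R$ is generated additively by its units. Hence the available elements form a submodule. It contains the support of $\mu$, so it is $L$. The same holds for $\nu$. It follows that, for some positive $\ep \in R$ and some profiles $\mu'$ and $\nu'$,
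\[ \mu \sim \mu' + \ep\kappa, \qquad \nu \sim \nu' + \ep\kappa. \]

Finally, let $t$ be a power of $2$ with $(t-1)\ep \ge 1$. For $0 \le i < t$, the profile $(t-1-i)\mu + i\nu$ is equivalent to $\xi_i + \kappa$ for some profile $\xi_i$. Therefore,
\[ (t-i)\mu + i\nu \;\sim\; \xi_i + \mu + \kappa \;\sim\; \xi_i + \nu + \kappa \;\sim\; (t-1-i)\mu + (i+1)\nu. \]
Thus $t\mu \sim t\nu$, and we divide by $t$.
\end{proof}

\subsection{Carrying out the moves}

A model is \emph{layered} if $\Omega$ is partitioned into sets $\Omega_1, \dots, \Omega_\ell$ of equal size such that every diagonal entry is $\tau$ and $\rho_{uv} = 0$ whenever $u \ne v$ lie in the same layer. Its \emph{profiles} are
\[ \mu_{ij}(\rho) = \frac{1}{|\Omega|} \sum_{u \in \Omega_i,\, v \in \Omega_j} [\rho_{uv}] \qquad (i < j). \]
We say that the position $(u,v)$ \emph{contributes} $[\rho_{uv}]/|\Omega|$.

Suppose that the models $\rho^a$ in Lemma \ref{lem:glue} are layered, with the same layers. Since the columns of $H$ are orthogonal, $\tilde\rho$ is then layered, with layers $\Omega_i \times N \times \Phi$. Likewise, if the positive integer $t$ is a unit, then the direct sum of $t$ copies of a layered model is layered and has the same profiles.

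\begin{lem}
\label{lem:scale}
Let $\rho$ be a layered model, and choose a positive unit $r_e$ for each $2$-subset $e$ of $\Omega$. One can glue copies of $\rho$ so that, for some positive unit $\lambda$, the following holds for every $e = \{u,v\}$. Each entry over $(u,v)$ is $0$ or $\pm\lambda r_e\rho_{uv}$, and together these entries contribute $[\rho_{uv}]/|\Omega|$. In particular, the profiles do not change.
\end{lem}

\begin{proof}
By Theorem \ref{thm:seberry}, there are Hadamard matrices $H_e$ whose orders $h_e$ are units and are proportional to the $r_e$. Let $\Phi = \prod_e \Z/h_e\Z$ and $H = \bigotimes_e H_e$. Write $\Omega/e$ for the set $\Omega$ with the two points of $e$ identified, and let
\[ N = \prod_e (\Z/h_e\Z)^{\Omega/e}. \]
Define the $e$-component of $c_a(u)$ to be the vector with $a_e$ in the coordinate given by $u$ and with zeros elsewhere.

Fix $e = \{u,v\}$. The difference $c_a(u) - c_a(v)$ does not depend on $a_e$, and it determines every other coordinate of $a$. Thus there are $|\Phi|/h_e$ cells at $e$, each obtained by letting $a_e$ vary. On a cell, $\sum_a H_{ax}H_{ay}$ is $\pm h_e$ if $x_e = y_e$ and is $0$ otherwise. Hence $|N||\Phi|^3/h_e^2$ of the entries over $(u,v)$ equal $\pm(h_e/|\Phi|)\rho_{uv}$, and the rest are $0$. Since $|\tilde\Omega| = |\Omega||N||\Phi|$, their total contribution is as claimed.
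\end{proof}

To perform a move we must prescribe the cells at all pairs at once. The following lemma plays the role that cyclotomy plays in Wilson's difference families \cite{Wilson}.

\begin{lem}
\label{lem:offsets}
Let $B$ and $\Omega$ be finite sets, and let $\mathcal{P}_e$ be a partition of $B$ for each $2$-subset $e$ of $\Omega$. For all sufficiently large $j$, there are a set $U$ of size $2^j$, a finite abelian $2$-group $N$, and functions $c_a : \Omega \to N$ for $a \in \Phi = B \times U$ with the following property. Each cell at $e$ projects bijectively onto a part of $\mathcal{P}_e$, and each part arises from exactly $|U|$ cells.
\end{lem}

\begin{proof}
We work with rational functions over $\F_2$ in indeterminates $x_u$ and $y_{\beta,u}$, where $u \in \Omega$ and $\beta \in B$. For $e = \{u,v\}$, define the slope
\[ s_{\beta,e} = \frac{y_{\beta,u} - y_{\beta,v}}{x_u - x_v}. \]
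These slopes are linearly independent over $\F_2$. Indeed, the coefficient of $y_{\beta,u}$ in a relation is a combination of the functions $1/(x_u - x_v)$ with $v \ne u$, and these have distinct poles.

Let $U$ be the $\F_2$-span of all $s_{\beta,e} - s_{\beta',e}$ with $\beta$ and $\beta'$ in the same part of $\mathcal{P}_e$, together with as many further indeterminates as are needed to reach size $2^j$. By independence, $s_{\beta,e} - s_{\beta',e} \in U$ if and only if $\beta$ and $\beta'$ lie in the same part of $\mathcal{P}_e$.

For $a = (\beta,z) \in B \times U$, put $c_a(u) = y_{\beta,u} + zx_u$, and let $N$ be the additive group generated by these elements. Then
\[ c_a(u) - c_a(v) = (x_u - x_v)(s_{\beta,e} + z). \]
Thus the cell of $(\beta,z)$ at $e$ consists of the pairs $(\beta', z + s_{\beta,e} - s_{\beta',e})$, where $\beta'$ runs over the part containing $\beta$.
\end{proof}

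\begin{prop}
\label{prop:move}
Let $\rho$ be a layered model, and suppose that a move takes $\mu_{ij}(\rho)$ to $\nu$. Then there is a layered model $\tilde\rho$ with $\mu_{ij}(\tilde\rho) = \nu$ and with all other profiles the same as those of $\rho$.
\end{prop}

\begin{proof}
Write the move as in \eqref{eq:move}. We may assume $\gamma, \delta \ne 0$, since otherwise it changes nothing.

First, we arrange that $\Omega_i \times \Omega_j$ has disjoint subsets $S$ and $S'$, whose entries are associates of $\gamma$ and of $\delta$, and which contribute at least $w[\gamma]$ and $w[\delta]$, respectively. This already holds if $\gamma$ and $\delta$ are not associates. If they are, use Lemma \ref{lem:scale} to make all associates of $\gamma$ in $\Omega_i \times \Omega_j$ equal to $\pm\lambda\gamma$ for one unit $\lambda$. After passing to a direct sum of copies, we may assume that $w|\Omega|/\lambda^2$ is an integer. Let $S$ consist of that many of these positions, and let $S'$ consist of the others.

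Next, apply Lemma \ref{lem:scale}, and replace $S$ and $S'$ by the nonzero positions over them. We may now assume that the entries on $S$ are $\pm\lambda\gamma$ and those on $S'$ are $\pm\lambda\delta$, for a single unit $\lambda$. Comparing contributions gives $|S|, |S'| \ge w|\Omega|/\lambda^2$.

Let $\Gamma$ be the direct product of $\ell$ cyclic groups, one acting regularly on each layer. It is transitive on $\Omega_i \times \Omega_j$, and its order is a unit. Let $B$ be a list containing each element of $\Gamma$ the same number of times, and set $\rho^\beta_{uv} = \rho_{\beta(u)\beta(v)}$ for $\beta \in B$. We choose the number of repetitions so that $|B|$ is a unit and
\[ t = \frac{w|\Omega||B|}{\lambda^2|\Omega_i||\Omega_j|} \]
is an integer.

Each $(u,v) \in \Omega_i \times \Omega_j$ is mapped into $S$ by at least $t$ members of $B$, and into $S'$ by at least $t$ others. Let $\mathcal{P}_{\{u,v\}}$ consist of $t$ pairs, each with one member of either kind, together with singletons. For every other $2$-subset $e$, let $\mathcal{P}_e$ consist of singletons. Apply Lemma \ref{lem:offsets}, with $U$ so large that a Hadamard matrix $H$ of order $|\Phi| = |B||U|$ exists. Glue the models $\rho^{(\beta,z)} = \rho^\beta$ by Lemma \ref{lem:glue}.

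It remains to compute the profiles. Each cell at $\{u,v\}$ accounts for $|N||\Phi|^2$ entries over $(u,v)$. For a cell $\{a\}$, these are $\pm\rho^a_{uv}/|\Phi|$, and they contribute
\[ \frac{[\rho^a_{uv}]}{|\Omega||\Phi|}. \]
If every cell were a singleton, the profiles would therefore be those of $\rho$. For a cell $\{a,b\}$, the sign $H_{ax}H_{bx}H_{ay}H_{by}$ is $+1$ for exactly half of the pairs $(x,y)$. Half of the entries are thus $\pm\lambda(\gamma+\delta)/|\Phi|$, and half are $\pm\lambda(\gamma-\delta)/|\Phi|$. This cell contributes
\[ \frac{\lambda^2}{|\Omega||\Phi|} \cdot \frac{[\gamma+\delta] + [\gamma-\delta]}{2} \qquad \text{in place of} \qquad \frac{\lambda^2}{|\Omega||\Phi|}\big([\gamma] + [\delta]\big). \]
The number of such cells is $t|U||\Omega_i||\Omega_j| = w|\Omega||\Phi|/\lambda^2$, so the total change is exactly \eqref{eq:move}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signed}]
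Let $\rho$ be the model on $\Omega$ from Lemma \ref{lem:start}. It is injective, so
\[ \langle \alpha, \beta \rangle := \tau(\alpha\beta^*) = |\Omega|^{-1}\tr\big(\rho(\alpha)\rho(\beta)^\top\big) \]
is a positive definite symmetric form on $\Delta$. The involution is an isometry, and $\langle 1,1 \rangle = 1$. Hence $\Delta$ has an orthogonal $R$-basis $\beta_0 = 1, \beta_1, \dots, \beta_{n-1}$ with $\beta_k^* = \pm\beta_k$. If $R = \Q$, we can choose it to contain a basis of the given subspace. Let $\eta_0, \dots, \eta_{n-1}$ be the dual basis. Then $\eta_0 = \tau$, and $\eta_1, \dots, \eta_{n-1}$ is a basis of $L$.

Identify $\Omega$ with a finite field, and let $\Sigma$ be its affine group. This group is sharply $2$-transitive, and its order $|\Omega|(|\Omega|-1)$ is a unit. The direct sum of the models $(\rho_{g(u)g(v)})_{u,v}$, for $g \in \Sigma$, is a layered model on $\Omega \times \Sigma$ with layers $\{u\} \times \Sigma$. All of its profiles are equal to
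\[ \mu = \frac{1}{|\Omega||\Sigma|} \sum_{u \ne v} [\rho_{uv}], \]
and the support of $\mu$ generates $L$. As a bilinear form on $\Delta$, the moment of $\mu$ is
\[ (\alpha,\beta) \mapsto |\Sigma|^{-1}\big(\langle \alpha,\beta \rangle - \tau(\alpha)\tau(\beta)\big). \]
This is also the moment of
\[ \nu = \frac{1}{|\Sigma|} \sum_{k=1}^{n-1} \langle \beta_k, \beta_k \rangle [\eta_k]. \]
By Lemma \ref{lem:moves}, $\mu \sim \nu$.

Applying Proposition \ref{prop:move} finitely many times, we obtain a layered model all of whose profiles are $\nu$. Each nonzero entry in $\Omega_i \times \Omega_j$, for $i < j$, is then an associate of one of $\eta_1, \dots, \eta_{n-1}$, and each of these occurs. By Lemma \ref{lem:scale}, there is a layered model $\sigma$ in which all these entries have the form $\pm\lambda\eta_k$ for a single unit $\lambda$. The transposed entries have the same form, because $\eta_k(\alpha^*) = \pm\eta_k(\alpha)$. Thus $Y_0 = I$ and $Y_k = \lambda^{-1}\sigma(\beta_k)$, for $1 \le k < n$, form a signed basis, and $\sigma$ is the required isomorphism.
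\end{proof}

\section{Schur rings in extraspecial groups}
\label{sect:twist}

\subsection{An abelian Schur ring}

Let $T$ and $P_0, \dots, P_n$ be as in Subsection \ref{sub:pds}, and let $V = T \times T$. We partition $V$ into the $3n+4$ nonempty sets
\[ \{(0,0)\}, \qquad B_k = \{(0,u) : u \in P_k\}, \qquad C_k^\ep = \{(t,u) : t \in P_k,\ t \cdot u = \ep\}, \]
where $0 \le k \le n$ and $\ep \in \F_2$.

\begin{lem}
\label{lem:abelian}
The $R$-span $\calT$ of these sets is a subalgebra of $R[V]$ isomorphic to $R^{3n+4}$.
\end{lem}

\begin{proof}
For $(a,b) \in V$, let $\chi_{a,b}(t,u) = (-1)^{b \cdot t + a \cdot u}$. Since $2$ is a unit, these characters identify $R[V]$ with the algebra of functions $V \to R$. We have $\chi_{a,b}(B_k) = \theta_k(a)$, and summing first over $u$ gives
\begin{align*}
\chi_{a,b}(C_k^0 + C_k^1) &= \begin{cases} q^2\theta_k(b) & \text{if } a = 0,\\ 0 & \text{otherwise,} \end{cases}\\
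\chi_{a,b}(C_k^0 - C_k^1) &= \begin{cases} q^2(-1)^{a \cdot b} & \text{if } a \in P_k,\\ 0 & \text{otherwise.} \end{cases}
\end{align*}
By \eqref{eq:theta}, all of these values depend only on which of the $3n+4$ sets contains $(a,b)$. Comparing dimensions shows that $\Q\calT$ corresponds to the algebra of all rational-valued functions that are constant on these sets. The result follows, since $\calT = \Q\calT \cap R[V]$.
\end{proof}

\subsection{The twisted group}

We now modify the translations of an elementary abelian group by linear maps; compare \cite[Section 3]{DPSS}. On $\F_2 \times V$, we precede the translation by $(\ep',t',u')$ with the linear map $(\ep,t,u) \mapsto (\ep + u \cdot t', t, u)$. The resulting maps form a regular group $G$, with multiplication
\[ (\ep,t,u)(\ep',t',u') = (\ep + \ep' + u \cdot t',\ t + t',\ u + u'). \]
This group is extraspecial of order $2q^4$. Its center is generated by $z = (1,0,0)$, and $G/\langle z \rangle = V$.

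Define matrices in $M_T(R)$ by $X_te_a = e_{a+t}$ and $Z_ue_a = (-1)^{u \cdot a}e_a$, where $(e_a)_{a \in T}$ is the standard basis. Then $\pi(\ep,t,u) = (-1)^\ep X_tZ_u$ is a representation of $G$ by orthogonal matrices. The matrices $X_tZ_u$ form an $R$-basis of $M_T(R)$, and the coefficient of $X_tZ_u$ in a matrix $M$ is
\begin{equation}
\label{eq:coeff}
q^{-2} \sum_{a \in T} (-1)^{u \cdot a} M_{a+t,a}.
\end{equation}
Splitting $R[G]$ by the central idempotents $(1 \pm z)/2$, we obtain an isomorphism
\begin{equation}
\label{eq:split}
R[G] \cong R[V] \times M_T(R), \qquad g \mapsto (g\langle z \rangle, \pi(g)).
\end{equation}
Inversion acts trivially on the first factor and as transposition on the second.

\begin{prop}
\label{prop:schur}
Let $Y_0, \dots, Y_{n-1}$ be a signed basis of $s \times s$ matrices, with $R$-span $\Delta$, and let $q > s^3$ be a power of $2$. Then $G$ has a Schur ring $\calS$ with $R\calS \cong R^{4n+5} \times \Delta$. Inversion acts trivially on $R^{4n+5}$ and as transposition on $\Delta$.
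\end{prop}

\begin{proof}
First, we choose $c_0 = 0, c_1, \dots, c_s \in T$ such that the sums $c_i + c_j$, for $i < j$, span distinct lines. Take any $c_1 \ne 0$. Given $c_0, \dots, c_{i-1}$, choose $c_i$ outside all sets $c_j + \ell$, where $j < i$ and $\ell$ is a line already used. There are at most $s^3 < q$ such sets, so this is possible. The new sums lie on unused lines. No two of them lie on the same line, since that line would also contain their sum, which is an old sum.

We now sort the lines. Class $0$ consists of the lines spanned by $c_1, \dots, c_s$. For $1 \le k < n$, class $k$ consists of the lines spanned by those $c_i + c_j$ for which $(Y_k)_{ij} \ne 0$. Class $n$ consists of the remaining lines. These classes are disjoint and nonempty, and we use them to define $P_0, \dots, P_n$.

Each element of $P_0$ is uniquely $wc_i$, with $w \in \F_q^\times$ and $1 \le i \le s$. Define $\widehat{Y}_k \in M_T(R)$ by
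\[ (\widehat{Y}_k)_{wc_i,\,wc_j} = (Y_k)_{ij}, \]
with all other entries $0$. Thus $\widehat{Y}_k$ is a direct sum of $q-1$ copies of $Y_k$ and a zero matrix, and $\widehat{Y}_0$ is the diagonal idempotent supported on $P_0$. Let $\calD$ be the $R$-span of the $\widehat{Y}_k$ and the diagonal idempotents supported on $\{0\}, P_1, \dots, P_n$. It is an algebra, and
\[ \calD \cong R^{n+1} \times \Delta. \]

Next, we express $\calD$ in terms of subsets of $G$. Let $\widehat{B}_k = \{(0,0,u) : u \in P_k\}$. Then $\pi(\widehat{B}_k)$ is the diagonal matrix with entries $\theta_k(a)$. The $n+2$ matrices $I, \pi(\widehat{B}_0), \dots, \pi(\widehat{B}_n)$ are linearly independent, so by \eqref{eq:theta} they span the diagonal matrices in $\Q\calD$.

Let $1 \le k < n$, and write $Y_k^\top = (-1)^{\ep_k}Y_k$. By \eqref{eq:coeff}, the coefficient of $X_tZ_u$ in $\widehat{Y}_k$ vanishes unless $t \in P_k$. In that case $t = w(c_i + c_j)$ for a unique $w$ and a unique pair $\{i,j\}$, and the coefficient is
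\[ q^{-2}\Big((-1)^{u \cdot wc_j}(Y_k)_{ij} + (-1)^{u \cdot wc_i}(Y_k)_{ji}\Big) = \pm q^{-2}\big(1 + (-1)^{\ep_k + t \cdot u}\big). \]
It is therefore $\pm 2q^{-2}$ on $C_k^{\ep_k}$ and $0$ elsewhere. Using these signs, we choose one preimage in $G$ of each element of $C_k^{\ep_k}$ to obtain a set $D_k$ with
\[ \pi(D_k) = \frac{q^2}{2}\,\widehat{Y}_k. \]

Finally, let $\calS$ be the partition of $G$ into
\begin{itemize}
\item $\{1\}$ and $\{z\}$;
\item $\widehat{B}_k$ and $z\widehat{B}_k$, for $0 \le k \le n$;
\item $D_k$ and $zD_k$, for $1 \le k < n$;
\item the full preimages of the remaining sets $C_k^\ep$.
\end{itemize}
Under \eqref{eq:split}, the sums $S + zS$ of the listed pairs and the full preimages span $\Q\calT \times 0$ over $\Q$. The differences $S - zS$ map to $(0, 2\pi(S))$, so they span $0 \times \Q\calD$. Hence $\Q\calS = \Q\calT \times \Q\calD$, which is closed under multiplication and inversion. The parts are the minimal nonempty subsets of $G$ lying in $\Q\calS$, so inversion permutes them, and $\calS$ is a Schur ring.

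The matrices used to define $\calD$ have disjoint supports and entries in $\{0,\pm1\}$, so $\Q\calD \cap M_T(R) = \calD$. By \eqref{eq:split} and Lemma \ref{lem:abelian},
\[ R\calS = \Q\calS \cap R[G] \cong \calT \times \calD \cong R^{4n+5} \times \Delta. \qedhere \]
\end{proof}

\begin{ex}
The matrices of left multiplication by $1, i, j, k$ on the rational Hamilton quaternions $\mathbb{H}$ form a signed basis with $n = s = 4$. Taking $q = 128$ gives a Schur ring of rank $25$, over a group of order $2^{29}$, with $\Q\calS \cong \Q^{21} \times \mathbb{H}$.
\end{ex}

We can now prove the main result.

\begin{thm}
\label{thm:main}
Let $R$ be $\Q$ or $\Z_{(p)}$, where $p$ is an odd prime, and let $\Lambda$ be an $R$-order of rank $d$ with a positive involution. Then there is a Schur ring $\calS$ over an extraspecial $2$-group such that
\[ R\calS \cong R^{4d+10} \times \Lambda. \]
Inversion acts trivially on the first factor and as the given involution on $\Lambda$.
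\end{thm}

\begin{proof}
Apply Proposition \ref{prop:schur} to the signed basis of $\Lambda \times R$ from Theorem \ref{thm:signed}, for which $n = d+1$.
\end{proof}

\begin{rem}
If $G$ is a proper subgroup of a finite group $G'$, then adding the part $G' - G$ gives a Schur ring over $G'$ with rational algebra $\Q \times \Q\calS$. Thus $\Q\Lambda$ also occurs over every sufficiently large alternating group.
\end{rem}

\section{Schur indices and blocks}
\label{sect:conseq}

\subsection{Simple components}

\begin{cor}
\label{cor:components}
Let $D$ be a finite-dimensional division algebra over $\Q$, and let $r \ge 1$. The following are equivalent:
\begin{itemize}
\item[(a)] $M_r(D)$ is a simple component of the rational adjacency algebra of an association scheme;
\item[(b)] $M_r(D)$ is a simple component of $\Q\calS$ for a Schur ring $\calS$ over an extraspecial $2$-group;
\item[(c)] $D$ satisfies (i) or (ii) of Theorem \ref{thm:albert}.
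\end{itemize}
\end{cor}

\begin{proof}
If (c) holds, then $D$ has a positive involution, and conjugate transposition is a positive involution of $M_r(D)$. Theorem \ref{thm:main} gives (b), and (b) implies (a).

Suppose that (a) holds, with adjacency algebra $A$, and take a minimal left ideal in the component $M_r(D)$. Its orthogonal complement for the form $\tr(xy^\top)$ is also a left ideal. The orthogonal projection onto it is therefore right multiplication by an idempotent $e$. This projection is self-adjoint, so $e^\top = e$. Hence $eAe \cong D$ is closed under transposition and has a positive involution. Now (c) follows from Theorem \ref{thm:albert}.
\end{proof}

\begin{cor}
\label{cor:index}
For every CM field $K$ and every $m \ge 1$, some Schur ring over an extraspecial $2$-group has an irreducible character with field of values $K$ and Schur index $m$.
\end{cor}

\begin{proof}
Let $v$ be a place of $K$ above a rational prime that splits completely, so that $v \ne \bar v$. By the description of the Brauer group of a number field \cite[Chapter 18]{Pierce}, there is a division algebra with center $K$ whose invariants are $1/m$ at $v$, $-1/m$ at $\bar v$, and $0$ elsewhere. Its index is $m$, and Corollary \ref{cor:components} applies to it.
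\end{proof}

\begin{ex}
The only roots of unity in $\Q(\sqrt{-7})$ are $\pm1$. By the Benard--Schacher theorem, a character of a finite group with this field of values has Schur index at most $2$. For association schemes, every index occurs.
\end{ex}

\begin{ex}
\label{ex:cubic}
By Corollary \ref{cor:components}, the fields of values of irreducible characters of Schur rings are exactly the totally real fields and the CM fields. For instance, $x^3 - 4x + 1$ is irreducible with discriminant $229$, so it defines a totally real cubic field that lies in no cyclotomic field. Theorem \ref{thm:main} places this field in a symmetric Schur ring of rank $25$. Thus the questions of Herman and Norton have negative answers even for schemes with a regular automorphism group.
\end{ex}

\subsection{Modular adjacency algebras}

A \emph{block} of a finite-dimensional algebra is an indecomposable direct factor.

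\begin{cor}
\label{cor:blocks}
Let $p$ be an odd prime. An $\F_p$-algebra is a block of the adjacency algebra of some scheme over $\F_p$ if and only if it is a block of $\Lambda/p\Lambda$ for some $\Z_{(p)}$-order $\Lambda$ with a positive involution. Every such block occurs in a Schur ring over an extraspecial $2$-group.
\end{cor}

\begin{proof}
The adjacency algebra of a scheme over $\Z_{(p)}$ is such an order, and its reduction modulo $p$ is the adjacency algebra over $\F_p$. For the converse, reduce the isomorphism of Theorem \ref{thm:main} modulo $p$.
\end{proof}

\begin{ex}
Let $\Lambda$ consist of the matrices in $M_r(\Z_{(p)})$ that are upper triangular modulo $p$. Let $F$ be the sum of $pI$ and the antidiagonal permutation matrix. Then $F$ is positive definite and invertible over $\Z_{(p)}$, and $\alpha^* = F^{-1}\alpha^\top F$ is a positive involution that preserves $\Lambda$. The algebra $\Q\Lambda = M_r(\Q)$ has one irreducible character, while $\Lambda/p\Lambda$ has at least $r$ nonisomorphic one-dimensional modules. For a Schur ring, the number of simple modules in characteristic $p$ can therefore exceed the number of irreducible characters by an arbitrarily large amount, even when $p$ does not divide the order of the group.
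\end{ex}

\subsection{Jordan schemes}

A \emph{Jordan scheme} \cite{MRK} is defined like an association scheme, except that the span of its matrices need only be closed under the product $x \circ y = (xy + yx)/2$. Ohisa and Yanagisawa \cite{OhisaYanagisawa} raise the question of which Jordan algebras occur, and they answer it for thin Jordan schemes over the real and complex numbers. Over $\Q$, we can show that the evident necessary condition is sufficient up to factors equal to $\Q$.

\begin{cor}
\label{cor:jordan}
Let $\calJ$ be a subspace of $M_r(\Q)$ that contains $I$ and is closed under transposition and under $\circ$. Then, for some $m$, the Jordan algebra $\Q^m \times \calJ$ is the adjacency algebra of a Jordan scheme.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:signed} to $\Lambda = M_r(\Q)$ and the subspace $\calJ \times \Q$. In the partition of Proposition \ref{prop:schur}, merge $D_k$ with $zD_k$ whenever $Y_k$ lies outside this subspace. This removes exactly those $\widehat{Y}_k$ from the span. The new span is isomorphic to $\Q^{4n+6} \times \calJ$, and it is closed under inversion and under $\circ$.
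\end{proof}

\section{Possible next steps}
\label{sect:next}

Our results decide which algebras occur, but they say little about the schemes in which they first occur. Here are some questions that remain.

\begin{itemize}
\item[(1)] We have not bounded the order of the group in Theorem \ref{thm:main}. What is the smallest scheme with a character of Schur index $m$ whose field of values contains no primitive $m$-th root of unity?

\item[(2)] Can the number $4d+10$ of trivial factors be replaced by an absolute constant? At least one such factor is needed in general, because of the valency character.

\item[(3)] The center of $G$ is a union of parts in all of our examples. Which division algebras occur in primitive Schur rings?

\item[(4)] Does Corollary \ref{cor:blocks} have an analogue for $p = 2$? Other groups would be needed, since a Schur ring over a $2$-group is a local algebra in characteristic $2$. The groups of odd order in \cite{DPSS} are natural candidates.
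\end{itemize}

\end{document}
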